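\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\mls}{\mathscr}
\newcommand{\Site}{\mathbf{S}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\can}{\mathrm{can}}
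\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Bcy}{\mathrm{B}}

\begin{document}

\title[Perfect complexes and semiregularity]{Deformation theory of perfect complexes and semiregularity in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Lieblich and Olsson on determinants and traces to $K$-theory and the full semiregularity map. For smooth proper varieties in characteristic $p$ with torsion-free crystalline cohomology and degenerate Hodge spectral sequence, we show that the semiregularity map annihilates all obstructions in the ordinary case and in dimension at most $3$, and that this fails in dimension $4$ for every $p$. We also prove lifting theorems for semiregular complexes in positive and mixed characteristic, with no relation imposed between $p$ and the dimension.
\end{abstract}

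\maketitle

\section{Introduction}

\begin{pg}
This article establishes the following extension of the relation between determinants and traces in deformation theory.

\begin{thm}[Informal statement]
In every characteristic, the semiregularity map sends the obstruction class of a perfect complex to an invariant of its class in $K$-theory. On a variety in characteristic $p$ with well-behaved cohomology, it annihilates all obstructions if the variety is ordinary or has dimension at most $3$, and it can fail to do so in dimension $4$. Nevertheless, a semiregular complex on such a variety deforms over a reduced base exactly when its class in $K$-theory does.
\end{thm}

Lieblich and Olsson \cite[1.6]{LO} proved, on any ringed site, that the trace carries the deformation theory of a perfect complex to that of its determinant. The trace is only the first component of the semiregularity map of Bloch and Buchweitz--Flenner. In characteristic $0$ the other components are understood through Pridham's proof of the semiregularity conjectures \cite{Pridham}. Our main concern is what happens in positive and mixed characteristic.
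\end{pg}

\begin{pg}
Let $\Site$ be a site, let $\Lambda$ be a ring, and let $\mls O'\to\mls O$ be a surjection of sheaves of $\Lambda$-algebras whose kernel $I$ has square zero. A perfect complex $E$ of $\mls O$-modules has an obstruction class $\omega(E)\in\Ext^2(E,E\otimes I)$. If $E'$ is a deformation of $E$ to $\mls O'$, then $\alpha\in\Ext^1(E,E\otimes I)$ gives another deformation $\alpha*E'$, and $\beta\in\Ext^0(E,E\otimes I)$ gives an automorphism $1+\beta$ of $E'$.

Let $\HH(\mls O;I)=\mls O\otimes_{\mls O\otimes_\Lambda\mls O}I$ be the Hochschild complex. The \emph{semiregularity map}
$$
\sigma_E:\Ext^i(E,E\otimes I)\to H^i(\Site,\HH(\mls O;I))
$$
is recalled in \ref{P:trace}. Its composite with $\HH(\mls O;I)\to I$ is the usual trace.

Let $\mls K(\mls O)$ be the sheaf of connective $K$-theory spectra, and let $\mls K(\mls O',I)$ be the fiber of $\mls K(\mls O')\to\mls K(\mls O)$. The obstruction to lifting the section $[E]$ of $\mls K(\mls O)$ is a class $\partial[E]\in H^1(\Site,\mls K(\mls O',I))$. Two lifts differ by a class in $H^0$, and an automorphism of a lift gives a class in $H^{-1}$.
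\end{pg}

\begin{thm}\label{T:trace}
There is a natural map $\chi:\mls K(\mls O',I)\to\HH(\mls O;I)[1]$ such that for all $E$, $E'$, $\alpha$ and $\beta$ as above:

{\rm (i)} $\sigma_E(\omega(E))=\chi(\partial[E])$.

{\rm (ii)} $\sigma_E(\alpha)=\chi([\alpha*E']-[E'])$.

{\rm (iii)} $\sigma_E(\beta)=\chi([1+\beta])$.

\noindent The composite of $\chi$ with $\HH(\mls O;I)[1]\to I[1]$ is the determinant. Projecting to $I$ therefore gives the three parts of \cite[1.6]{LO}.
\end{thm}

\begin{pg}\label{P:setup}
Theorem \ref{T:trace} is formal, and the substance of the article lies in evaluating the right side of (i). Let $k$ be an algebraically closed field of characteristic $p>0$. By an \emph{extension} we mean a surjection $A'\to A$ of Artinian local rings with residue field $k$ whose kernel $I$ has square zero. It is \emph{small} if $\m_{A'}I=0$. If $X$ is smooth and proper over $A'$ and $E$ is a perfect complex on $X_A$, we regard $\sigma_E(\omega(E))$ as an element of
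$$
\HH_{-2}(X;I):=\pi_{-2}(\HH(X/A')\otimes_{A'}I).
$$
We say that \emph{$\sigma$ annihilates all obstructions} on a smooth proper $k$-variety $Y$ if $\sigma_E(\omega(E))=0$ for every extension $A'\to A$ of $k$-algebras and every perfect complex $E$ on $Y_A$. A perfect complex $E$ on $Y$ is \emph{semiregular} if $\sigma_E:\Ext^2(E,E)\to\HH_{-2}(Y/k)$ is injective.

Line bundles are semiregular and Picard schemes can be nonreduced, so some hypothesis on the variety is needed. A smooth proper $k$-variety is \emph{Mazur--Ogus} if its crystalline cohomology is torsion-free and its Hodge--de Rham spectral sequence degenerates at $E_1$. Curves, abelian varieties, K3 surfaces, smooth complete intersections, and their products are examples. It is \emph{ordinary} if $H^j(d\Omega^i)=0$ for all $i$ and $j$ \cite[\S 7]{BK}.
\end{pg}

\begin{thm}\label{T:rigid}
{\rm (i)} Let $A'\to A$ be an extension and let $X$ be smooth and proper over $A'$, with $X_k$ Mazur--Ogus. Assume that $X_k$ is ordinary or that $\m_{A'}$ is principal. Then for perfect complexes $E$ on $X_A$, the class $\sigma_E(\omega(E))$ depends only on $[E_k]\in K_0(X_k)$.

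{\rm (ii)} Let $X$ be a Mazur--Ogus variety and $A'\to A$ an extension of $k$-algebras, with $A$ a complete intersection. Then $\sigma_E(\omega(E))=0$ for every perfect complex $E$ on $X_A$.

{\rm (iii)} On a Mazur--Ogus variety which is ordinary or has dimension at most $3$, the map $\sigma$ annihilates all obstructions.
\end{thm}

Both conditions in (iii) are sharp, in the following sense.

\begin{thm}\label{T:fail}
Let $Z$ be an ordinary elliptic curve over $k$.

{\rm (i)} Let $X$ be a Mazur--Ogus variety of dimension $\delta$. Then $\sigma$ annihilates all obstructions on $X\times Z^{\delta+2}$ if and only if $X$ is ordinary.

{\rm (ii)} For every $p$ there are a smooth projective curve $X$, a small extension $A'\to A$ of $k$-algebras, and a vector bundle $E$ on $(X\times Z^3)_A$ with $\sigma_E(\omega(E))\neq0$. If $p$ is odd, $X$ can be any supersingular elliptic curve.
\end{thm}

Thus the semiregularity conjecture is false in every positive characteristic, and for odd $p$ it is false on an abelian fourfold. Its usual application to semiregular objects survives.

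\begin{thm}\label{T:lift}
Let $R$ be a complete Noetherian local ring with residue field $k$, and let $X$ be smooth and proper over $R$ with $X_k$ Mazur--Ogus. Assume that $R$ is reduced or that $X_k$ is ordinary. For a semiregular perfect complex $E$ on $X_k$ the following are equivalent.

{\rm (i)} The class $[E]$ lifts to $K_0(X_{R/\m^n})$ for every $n$.

{\rm (ii)} The deformation functor of $E$ is formally smooth over $R$.

{\rm (iii)} $E$ lifts to a perfect complex on $X$.
\end{thm}

Taking $R=k$ shows that semiregular complexes on Mazur--Ogus varieties are unobstructed. In mixed characteristic there is also a cohomological criterion.

\begin{thm}\label{T:padic}
Let $V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field, uniformizer $\pi$, and absolute ramification index $e$. Let $X$ be smooth and proper over $V$, with generic fiber $X_\eta$, and assume that all $H^j(X,\Omega^i_{X/V})$ are torsion-free. Put $X_n=X_{V/\pi^n}$. Let $m>e/(p-1)$ and let $E$ be a perfect complex on $X_m$ whose restriction $E_1$ to $X_1$ is semiregular. Then $E$ lifts to $X$ if and only if the crystalline Chern character of $E_1$ corresponds to an element of $\bigoplus_i\Fil^iH^{2i}_{\mathrm{dR}}(X_\eta)$.
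\end{thm}

If $e<p-1$ one can take $m=1$. For such $X$, of any dimension, this proves the $p$-adic variational Hodge conjecture of Fontaine and Messing for Chern characters of semiregular complexes. The bound on $m$ is optimal (Remark \ref{R:sharp}).

\begin{pg}
In characteristic $0$, curvilinear obstructions were treated by Bloch \cite{Bloch} and Buchweitz--Flenner \cite{BF}, and all obstructions by Pridham \cite{Pridham}; see also \cite{BLM}, and \cite{Perry} for noncommutative and equivariant versions. The Hochschild form of $\sigma$ is compared with the original one in \cite[\S 6.2]{BF2}. It has the advantage of involving no denominators. Theorem \ref{T:trace} is close to the identification of stable $K$-theory by Dundas and McCarthy \cite{DM}, and the idea of studying $\sigma$ through a trace map out of $K$-theory is Pridham's.

The closest predecessor of Theorem \ref{T:padic} is the work of Rienks \cite{Rienks}. He uses semiregularity to prove such a criterion for kernels of fully faithful Fourier--Mukai functors out of a variety with trivial canonical bundle, over divided power bases, when $p$ exceeds the dimension of the product. For line bundles see \cite[\S 3]{BO}. The formal lifting of rational $K$-theory classes was settled in \cite{BEK,AMMN}. Those results do not algebraize the lifts, and we use \cite[Theorem D]{AMMN} as an input.

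We do not give a criterion for $\sigma$ to annihilate all obstructions on an individual variety, without the auxiliary factor in Theorem \ref{T:fail} (i).
\end{pg}

\begin{pg}
Pridham's argument rests on the invariance of periodic cyclic homology under nilpotent thickenings, which fails in characteristic $p$. Our substitute is that relative $K$-groups of nilpotent thickenings are torsion. Over curvilinear and complete intersection bases we factor the map $\chi\partial$ through a torsion-free group. In the ordinary case we filter $\THH(X)$ so as to reduce to the determinant. For the counterexamples we construct a class over $k[\epsilon]$ on which $\chi$ is nonzero, and which dies in a larger ring where $z^{n-1}(z^n-\epsilon)$, for $n=p^2$, splits into linear factors of a special kind.
\end{pg}

\begin{pg}
Theorem \ref{T:trace} is proved in Section \ref{S:trace}. Sections \ref{S:TC} and \ref{S:MO} contain what we need about topological cyclic homology. Theorems \ref{T:rigid} and \ref{T:fail} are proved in Sections \ref{S:rigid} and \ref{S:fail}, and the two lifting theorems in Section \ref{S:lift}.
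\end{pg}

\subsection{Conventions}
Rings are commutative, varieties are connected, tensor products are derived, and sheaves of spaces or spectra are hypercomplete. Deformations of a complex form an $\infty$-groupoid, so no vanishing of negative $\Ext$-groups is needed. The $K$-theory of a scheme is nonconnective. A spectrum is $c$-connective if $\pi_i=0$ for $i<c$. We write $\Sph$ for the sphere spectrum, $\T$ for the circle group, and $W=W(k)$. For a functor $F$, a $B$-scheme $X$, and an ideal $J\subset B$, we write $F(X,J)$ for the fiber of $F(X)\to F(X_{B/J})$.

\section{The semiregularity map and $K$-theory}\label{S:trace}

\begin{pg}\label{P:trace}
We start with the punctual case. Let $R$ be a $\Lambda$-algebra, $N$ a module over $R\otimes_\Lambda R$, and $E$ a perfect $R$-module. Evaluation $E^\vee\otimes_\Lambda E\to R$ gives
$$
\tr_E:\RHom(E,E\otimes_RN)\simeq(E^\vee\otimes_\Lambda E)\otimes_{R\otimes_\Lambda R}N\to\HH(R/\Lambda;N).
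$$
This map is natural in the triple $(R,N,E)$, and $E\mapsto\tr_E(\mathrm{id})$ is the composite of $\Perf(R)^\simeq\to K(R)$ with the Dennis trace. See \cite{HSS} for these facts at the level of $\infty$-categories. The map $\sigma_E$ is $\tr_E$ for $N=I$.
\end{pg}

\begin{pg}
Let $R'\to R$ be a surjection with square-zero kernel $I$, and put $Q=\tau_{\leq1}(R\otimes_{R'}R)$. There are two ring maps $i_1,i_2:R\to Q$ with a common retraction $\mu$, and a fiber sequence of bimodules
\begin{equation}\label{E:Q}
I[1]\to Q\xrightarrow{\mu}R.
\end{equation}
The fiber of $i_1$ is $\tau_{\leq0}(R\otimes_{R'}I)=I$, so $R'\simeq R\times_QR$.
\end{pg}

\begin{lem}\label{L:def}
The space of deformations of $E$ to $R'$ is naturally equivalent to the space of lifts $s:E\to E\otimes_RQ$ of $\mathrm{id}_E$.
\end{lem}
\begin{proof}
By Milnor patching \cite[\S 16.2]{SAG} we have $\Perf(R')\simeq\Perf(R)\times_{\Perf(Q)}\Perf(R)$. An object on the right consists of $E_1$, $E_2$ and an equivalence $f:i_2^*E_2\to i_1^*E_1$, and $\mu^*f$ identifies $E_2$ with $E_1$. Since $\mu^*$ is conservative, a deformation of $E$ is thus a map $i_2^*E\to i_1^*E$ lifting the identity. Now use adjunction.
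\end{proof}

The square $R'\simeq R\times_QR$ is equivalent to the one used in \cite[\S 9]{LO}. In these terms $\omega(E)$ is the boundary of $\mathrm{id}_E$ for the sequence \eqref{E:Q}, and $\alpha$ and $\beta$ act on lifts by translation. We normalize all signs by this description.

\begin{proof}[Proof of Theorem \ref{T:trace}]
The morphisms of pairs $(R',R')\to(R,Q)\to(R,R)$ give a commutative diagram
$$
\xymatrix{
\Perf(R')^\simeq\ar[r]\ar[d]&K(R')\ar[r]\ar[d]&\HH(R'/\Lambda)\ar[r]\ar[d]&\HH(R/\Lambda;Q)\ar[d]\\
\Perf(R)^\simeq\ar[r]&K(R)\ar[r]&\HH(R/\Lambda)\ar@{=}[r]&\HH(R/\Lambda).}
$$
Let $\chi:K(R',I)\to\HH(R/\Lambda;I)[1]$ be the map between the fibers of the second and fourth columns. By naturality of $\tr$, the top row sends the deformation $(E,s)$ to $\tr_E(s)$. Hence the map from deformations of $E$ to lifts of $\tr_E(\mathrm{id})$ is induced by the morphism of fiber sequences
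$$
\xymatrix{
\RHom(E,E\otimes I)[1]\ar[r]\ar[d]^{\sigma_E}&\RHom(E,E\otimes Q)\ar[r]\ar[d]^{\tr_E}&\RHom(E,E)\ar[d]^{\tr_E}\\
\HH(R/\Lambda;I)[1]\ar[r]&\HH(R/\Lambda;Q)\ar[r]&\HH(R/\Lambda).}
$$

On a site, apply this to $\mls O'(U)\to\mls O'(U)/I(U)$ and sheafify. The functors involved commute with filtered colimits of rings, so replacing $\mls O'(U)/I(U)$ by $\mls O(U)$ does not change the associated sheaves. The sheaf associated to $U\mapsto\Perf(\mls O(U))$ is the stack of perfect complexes \cite[5.4]{LO}. We therefore have both diagrams on derived global sections. Comparing boundary maps gives (i). Comparing the translation actions on the fibers, on $\pi_0$ and $\pi_1$, gives (ii) and (iii).

Finally, $\mls K(\mls O',I)$ is $1$-connective, and the determinant identifies its first homotopy sheaf with $1+I$. A map from it to $I[1]$ is determined by its effect on this sheaf. So the last assertion follows from (iii) for $E=\mls O$.
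\end{proof}

\begin{pg}\label{P:family}
Let $A'\to A$ be any surjection of $\Lambda$-algebras with square-zero kernel $I$. The last square of the first diagram gives a map
$$
\rho:\mathrm{fib}\big(\HH(A'/\Lambda)\to\HH(A/\Lambda)\big)\to\HH(A/\Lambda;I)[1]\to I[1],
$$
compatible with change of $\Lambda$. For $\Lambda=A'$, its composite with the boundary map is an $A'$-linear map $\kappa:\HH(A/A')\to I[2]$.

Let $X$ be flat, quasi-compact and quasi-separated over $A'$. The formation of $Q$ commutes with flat base change. By the K\"unneth formula, the maps $\chi$ and $\chi\partial$ for $X_A\subset X$ therefore induce maps
$$
\chi:K(X,I)\to\HH(X/A')\otimes_{A'}I[1],\qquad
\ob:K(X_A)\to\HH(X/A')\otimes_{A'}I[2],
$$
given by the Dennis trace followed by $1\otimes\rho$ and $1\otimes\kappa$ respectively. By Theorem \ref{T:trace} (i),
\begin{equation}\label{E:ob}
\ob([E])=\sigma_E(\omega(E)).
\end{equation}

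We need $\rho$ explicitly in one case. If $\Lambda=k$ and $A'=k\oplus I$, it comes from $\HH(A'/k)\to k\otimes_{A'}k$. It is therefore the $k$-linear map to $I[1]$ given on $\HH_1=\Omega^1_{A'/k}$ by
\begin{equation}\label{E:rho}
dx\mapsto\pm x,\qquad x\,dy\mapsto0\qquad(x,y\in I).
\end{equation}
For $G\otimes_k(k\oplus I)\to G$ it is the tensor product of this map with $\HH(G/k)\to G$.
\end{pg}

\section{Topological cyclic homology}\label{S:TC}

\begin{pg}\label{P:TC}
Our cyclotomic spectra are $p$-typical, $p$-complete and bounded below. For such an $N$ put $\TC^-(N)=N^{h\T}$ and $\TP(N)=N^{t\T}$. The spectrum $\TC(N)$ of cyclotomic maps $\Sph\to N$ is the fiber of $\can-\varphi:\TC^-(N)\to\TP(N)$, and the fiber of $\can$ is $N_{h\T}[1]$. If $N$ is $c$-connective then $\TC(N)$ is $(c-1)$-connective. See \cite{NS} and \cite[\S 2.1]{AMMN}.

The Dennis trace factors through the cyclotomic trace $K\to\TC$. Let $B$ be a ring in which $p$ is nilpotent, $J\subset B$ a nilpotent ideal, and $X$ a flat, quasi-compact and quasi-separated $B$-scheme. By \cite{McCarthy,GH} and Zariski descent,
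\begin{equation}\label{E:torsion}
K_*(X,J)\simeq\TC_*(X,J),\ \text{and these groups are $p$-power torsion.}
\end{equation}
\end{pg}

\begin{pg}
For a cyclotomic $\THH(B)$-module $N$ and a $B$-algebra $A$, put $N_A=N\otimes_{\THH(B)}\THH(A)$. Let $\TC(N,J)$ be the fiber of $\TC(N)\to\TC(N_{B/J})$. If $J^2=0$, the forgetful map from $\TC$ to the underlying spectrum, followed by $1\otimes\rho$, gives
$$
\chi:\TC(N,J)\to N\otimes_{\THH(B)}J[1].
$$
We again put $\ob=\chi\partial$. These maps are natural in $N$ and in $(B,J)$. For $N=\THH(X)$ they recover the maps of \ref{P:family} after composing with the cyclotomic trace.
\end{pg}

\begin{lem}\label{L:filt}
Let $\cdots\to N^1\to N^0$ be cyclotomic spectra whose connectivity tends to infinity. If each $N^i/N^{i+1}$ is $c$-connective with equivariantly null Frobenius, then $\TC(N^0)$ is $(c+1)$-connective.
\end{lem}
\begin{proof}
The spectra $\TC(N^i/N^{i+1})=(N^i/N^{i+1})_{h\T}[1]$ are $(c+1)$-connective, and so is $\TC(N^i)$ for large $i$.
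\end{proof}

\begin{lem}\label{L:conn}
Let $B$ and $J$ be as in \ref{P:TC}, and let $N$ be a $c$-connective cyclotomic $\THH(B)$-module.

{\rm (i)} $\TC(N,J)$ is $(c+1)$-connective.

{\rm (ii)} Suppose that $B$ is a $k$-algebra, $J^2=0$, and $N=M_B$ for a $c$-connective cyclotomic $\THH(k)$-module $M$. Then $\chi:\TC_{c+1}(N,J)\to\pi_cM\otimes_kJ$ is bijective.
\end{lem}
\begin{proof}
The $J$-adic filtration makes $\THH(B)$ a filtered cyclotomic ring, with Frobenius $\Fil^i\to(\Fil^{pi})^{tC_p}$ \cite[Appendix A]{AMMN}, and $\Fil^1=\THH(B,J)$. If $J^{l+1}=0$, then $\Fil^i$ of the cyclic bar construction vanishes in simplicial degrees $j$ with $(j+1)l<i$. So $\Fil^i$ is $(\lceil i/l\rceil-1)$-connective. For $i\geq1$ the Frobenius of $N\otimes_{\THH(B)}\gr^i$ is null, because $pi\geq i+1$. Now (i) follows from Lemma \ref{L:filt}.

In (ii) the $\gr^i$ with $i\geq2$ are $1$-connective, so the same lemma gives
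$$
\TC_{c+1}(N,J)=\pi_c(M\otimes_{\THH(k)}\gr^1)_{h\T}=\pi_cM\otimes_kJ.
$$
By naturality we may replace $B$ by $k\oplus J$, and then $\rho$ factors through $\gr^1$ by \eqref{E:rho}. The class corresponding to $v\otimes x$ has image $d(v\otimes x)=dv\otimes x\pm v\otimes dx$ in $\pi_{c+1}(M\otimes\gr^1)$, where $d$ is Connes' operator. The map $1\otimes\rho$ sends this to $\pm v\otimes x$.
\end{proof}

\begin{pg}\label{P:bar}
Let $\Lambda_m=\Sph[z]/z^m$ be the suspension spectrum of the pointed monoid $\{0,1,z,\dots,z^{m-1}\}$. There is an equivariant decomposition by weight
$$
\THH(\Lambda_m)=\bigoplus_{d\geq0}\Bcy_m[d],
$$
and the Frobenius multiplies weights by $p$. For a $k$-scheme $X$ we have $\THH(X_{k[z]/z^m})=\THH(X)\otimes\THH(\Lambda_m)$ as cyclotomic spectra, and similarly in several variables. For $0<d<m$ we have $\Bcy_m[d]=\Sigma^\infty(\T/C_d)_+$. For all $d>0$ the spectrum $\Bcy_m[d]$ is $2\lfloor(d-1)/m\rfloor$-connective, and for $d\geq m$ it is at least $1$-connective. See \cite{HM,Speirs}.
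\end{pg}

\section{Mazur--Ogus varieties}\label{S:MO}

\begin{pg}\label{P:BMS}
Let $X$ be smooth and proper over $k$. We use the following results of \cite{BMS}.

One has $\TC^-_*(k)=W[u,t]/(ut-p)$ with $|u|=2$ and $|t|=-2$. The map $\can$ inverts $t$, and $\varphi$ is Frobenius-semilinear with $\varphi(u)=t^{-1}$ and $\varphi(t)=pt$. Moreover $\TC^-(X)/t=\THH(X)$ and $\THH(X)/u=\HH(X/k)$ \cite[\S 6]{BMS}.

Let $\mls N^i\subset W\Omega^\bullet$ be the Nygaard filtration. The spectra $\TC^-(X)$, $\TP(X)$, $\TC(X)$ and $\HH(X/k)$ have compatible filtrations whose $i$th graded pieces are the cohomology of
$$
\mls N^i[2i],\qquad W\Omega^\bullet[2i],\qquad W\Omega^i_{\log}[i],\qquad\Omega^i[i].
$$
On graded pieces $t$ and $\can$ are the inclusions, $u$ is multiplication by $p$, and $\varphi$ is the crystalline Frobenius divided by $p^i$. One has $\mls N^i/p\mls N^{i-1}\simeq\Omega^{\geq i}$, and the divided Frobenius gives $\mls N^i/\mls N^{i+1}\simeq\tau^{\leq i}\Omega^\bullet$ \cite[\S\S 1, 8]{BMS}. The spectral sequences for $\TC^-$ and $\TP$ degenerate rationally, because the Adams operations act with distinct weights on the graded pieces \cite[\S 9.4]{BMS}.

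Write $D_d=\TC^-_d(X)$, and write $\bar a\in\HH_d(X/k)$ for the image of $a\in D_d$. For the rest of this section $X$ is Mazur--Ogus.
\end{pg}

\begin{lem}\label{L:free}
As a $\T$-equivariant $\THH(k)$-module, $\THH(X)$ is a finite sum $\bigoplus\THH(k)[d_j]$ with $|d_j|\leq\dim X$. In particular $D_*$ is free over $\TC^-_*(k)$, and $D_*/(u,t)=\HH_*(X/k)$.
\end{lem}
\begin{proof}
Let $b$ be the sum of the Hodge numbers $h^{a,j}$. The perfect $W$-complex $R\Gamma(\mls N^i)$ has cohomology of total rank $b$. The complex $\mls N^i/p$ is an extension of $\Omega^{\geq i}$ by $\tau^{\leq i-1}\Omega^\bullet$. By the Cartier isomorphism it has a filtration whose graded pieces are, up to Frobenius twist, the $\Omega^a[-a]$, each occurring once. Its cohomology thus has dimension at most $b$.

Equality must hold. Hence $H^*(\mls N^i)$ is torsion-free and surjects onto $H^*(\Omega^{\geq i})$ and $H^{*-i}(\Omega^i)$, and
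\begin{equation}\label{E:dims}
\dim H^m(\Omega^{\geq i})=\sum_{a\geq i}h^{a,m-a},\qquad
\dim H^m(\tau^{\leq i}\Omega^\bullet)=\sum_{a\leq i}h^{a,m-a}.
\end{equation}
By torsion-freeness the spectral sequences for $\TC^-$ and $\TP$ degenerate, so $D_*\to\HH_*(X/k)$ is surjective. Lifting a basis gives an equivariant map $\bigoplus\THH(k)[d_j]\to\THH(X)$ which is an equivalence modulo $u$. Both sides are bounded below, so it is an equivalence.
\end{proof}

\begin{lem}\label{L:ord}
If $X$ is ordinary, then $\THH(X)$ is a finite sum of shifts of $\THH(k)$ as a cyclotomic $\THH(k)$-module.
\end{lem}
\begin{proof}
By \cite[7.3]{BK} we have $H^j(\Omega^i_{\log})\otimes k=H^j(\Omega^i)$, and the Newton and Hodge polygons of $X$ agree. So the rank of $H^j(W\Omega^i_{\log})$, which is the multiplicity of the slope $i$ in $H^{i+j}_{\mathrm{crys}}$, equals $\dim H^j(\Omega^i_{\log})$. It follows that $H^j(W\Omega^i_{\log})$ is torsion-free, injects into $H^{i+j}_{\mathrm{crys}}$, and spans $H^j(\Omega^i)$. The spectral sequence for $\TC$ therefore degenerates, and $\TC_*(X)$ spans $\HH_*(X/k)$. Now choose the basis in the preceding proof from $\TC_*(X)$.
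\end{proof}

\begin{lem}\label{L:nonord}
If $X$ is not ordinary, then for some $d$ there are $a_1\in uD_{d-2}$ and $a_2\in D_d$ with $\can(a_2)=\varphi(a_1)$ and $\bar a_2\neq0$.
\end{lem}
\begin{proof}
Regard $D_*$ as a submodule of $\TP_*(X)$ through $\can$, and consider
$$
\Psi_d:D_{d+2}/uD_d\ \oplus\ D_d/tD_{d+2}\to\TP_d(X)/p,\qquad(a,b)\mapsto ta+\varphi(b).
$$
The groups $H^*(\mls N^i)$ are torsion-free, so $u$, $t$ and $p$ are injective on associated graded modules. Hence $\Psi_d$ is a filtered map with graded pieces
$$
H^m(\Omega^{\geq i+1})\oplus H^m(\tau^{\leq i}\Omega^\bullet)\to H^m(\Omega^\bullet),\qquad m=2i-d.
$$
By \eqref{E:dims} these are maps between spaces of equal dimension, so $\Psi_d$ is bijective exactly when all of them are. The cone of $\Omega^{\geq i+1}\oplus\tau^{\leq i}\Omega^\bullet\to\Omega^\bullet$ is $d\Omega^i[-i]$. Thus $\Psi_d$ is bijective for large $d$, but not for all $d$. Choose $d$ with $\Psi_d$ bijective and $\Psi_{d-2}$ not injective.

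A nonzero element of the kernel gives $a\in D_d$ and $b\in D_{d-2}$ with $a\equiv\varphi(ub)$ modulo $p\TP_d(X)$, and with $a\notin uD_*$ or $b\notin tD_*$. Suppose that $\bar a=0$, so that $a=ua'+ta''$. Since $u=pt^{-1}$, we get $\Psi_d(a'',-ub)=0$. Hence $a''\in uD_*$ and $ub\in tD_*$. Then $a\in uD_*$, and $b\in tD_*$ because $D_*/t$ is free over $k[u]$. This contradiction shows that $\bar a\neq0$.

Write $a-\varphi(ub)=pc$. By the surjectivity of $\Psi_d$ and Nakayama's lemma, $c=tx+\varphi(y)$ for some $x\in D_{d+2}$ and $y\in D_d$. Take $a_1=u(b+ty)$ and $a_2=a-ptx$.
\end{proof}

\section{Proof of Theorem \ref{T:rigid}}\label{S:rigid}

By \eqref{E:ob}, it suffices in each case to show that $\ob$ vanishes on $K_0(X_A,\m_A)=\TC_0(X_A,\m_A)$. For a constant family this gives $\ob=0$ on all of $K_0(X_A)$, since classes pulled back from $k$ lift to $A'$.

\subsection{The ordinary case}\label{SS:ord}
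Let $N$ be a cyclotomic $\THH(A')$-module such that $N_k$ is a finite sum $\bigoplus\THH(k)[d_j]$ of cyclotomic modules. We show that $\ob$ vanishes on $\TC_0(N_A,\m_A)$, by induction on the number of summands. By Lemma \ref{L:ord} this applies to $N=\THH(X)$.

Let $c=\min d_j$. By Nakayama's lemma $N$ is $c$-connective (and zero if there are no summands). By Lemma \ref{L:conn} (i), the generators with $d_j\leq c+1$ lift from $\TC_*(N_k)$ to $\TC_*(N)$. Any set of such lifts gives a cofiber sequence of cyclotomic modules $N'\to N\to N''$, where $N'$ is a sum of shifts of $\THH(A')$ and $N''_k$ is the sum of the remaining summands.

If $c\leq-3$, use the generators of degree $c$. Then $\pi_{-2}(N'\otimes I)=0$, so $\pi_{-2}(N\otimes I)\to\pi_{-2}(N''\otimes I)$ is injective. We conclude by induction.

If $c\geq-2$, use the generators of degrees $-2$ and $-1$. Then $N''$ is connective, so $\TC_0(N'_A,\m_A)\to\TC_0(N_A,\m_A)$ is surjective by Lemma \ref{L:conn} (i). We may thus assume that $N$ is $\THH(A')[-1]$ or $\THH(A')[-2]$. In the first case the target of $\ob$ is zero. In the second, $\ob$ factors through $\partial:K_2(A)\to K_1(A',I)$. This map is zero because the determinant embeds $K_1(A',I)=1+I$ in $K_1(A')$.

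\subsection{Curvilinear bases}
Suppose that $\m_{A'}=(\pi)$, that $A'$ has length $n$, and that $A=A'/\pi^m$ with $m<n\leq2m$. By \eqref{E:torsion} it suffices to factor $\ob$ through a torsion-free group. We work relative to a spherical monoid ring, in the manner of \cite[\S 11]{BMS} and \cite{AKN}.

Map $\Lambda_n$ to $A'$ by $z\mapsto\pi$. The periodic resolution of $\Z[z]/z^j$ over $\Z[z]/z^n$ shows that $A'\otimes_{\Lambda_n}\Lambda_j=A'/\pi^j$ for $1\leq j\leq n$. Consider the graded ring with $\T$-action $L=\THH(\Lambda_m/\Lambda_n)$, so that $A'\otimes_{\Lambda_n}L=\HH(A/A')$. The homology of $L$ is the Hochschild homology of $\Z[z]/z^m$ over $\Z[z]/z^n$. In weights below $n$ this agrees with the Hochschild homology over $\Z[z]$, which is a divided power algebra over $\Z[z]/z^m$ on a class of degree $2$ and weight $m$. So for $d<n$ the weight $d$ part $L_d$ has homology $\Z$, in degree $2\lfloor d/m\rfloor$. The homology of $L$ in degrees $0$, $1$, $2$ is $\Z[z]/z^m$, $0$, $(z^m)/(z^n)$, so $L_d$ is $3$-connective for $d\geq n$.

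Let $\bar L$ and $\bar B$ be the quotients of $L$ and $\THH(\Lambda_n)$ by the weights $\geq n$. Put
$$
\Phi(-)=\THH(X)\otimes_{\THH(\Lambda_n)}(-),
$$
and let $\Phi_0$ be the same functor with $A'$ in place of $X$. By connectivity, $\kappa$ factors through $A'\otimes_{\Lambda_n}\bar L$. Since $\THH(X_A)=\Phi(\THH(\Lambda_m))$, it follows that $\ob$ factors through $\pi_0\Phi(\bar L)^{h\T}$. We show that this group is torsion-free.

Put $M=\THH(X_k)$ and $D_*=\pi_*M^{h\T}$. Filtering by weight, the graded pieces of $\Phi(\bar L)$ are the $M\otimes L_d$. The homotopy groups of $\THH(k)\otimes L_d$ are even and free of rank one over $\THH_*(k)$, so this module is equivariantly an even shift of $\THH(k)$. This has two consequences. First, $\pi_*(M\otimes L_d)^{h\T}$ is a shift of $D_*$, and so is torsion-free by Lemma \ref{L:free}. Second, by evenness the generator $y_d$ of $\pi_*(\THH(k)\otimes L_d)^{h\T}$ lifts to $\pi_*\Phi_0(\bar L_{\geq d})^{h\T}$.

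The graded pieces of $\Phi(\bar B)^{h\T}$ are $M^{h\T}$ and the spectra $(M\otimes(\T/C_d)_+)^{h\T}=M^{hC_d}[1]$ for $0<d<n$. The latter have torsion homotopy groups, as $\pi_0\THH(k)^{hC_d}=W/pd$. So for every $a\in D_*$, some $p^ra$ lifts to $\pi_*\Phi(\bar B)^{h\T}$. Multiplying by the lift of $y_d$, we see that
$$
\pi_*\Phi(\bar L_{\geq d})^{h\T}\to\pi_*(M\otimes L_d)^{h\T}
$$
has torsion cokernel. This cokernel embeds in $\pi_{*-1}\Phi(\bar L_{\geq d+1})^{h\T}$, which we may assume to be torsion-free by descending induction on $d$. The cokernel therefore vanishes, and $\pi_*\Phi(\bar L_{\geq d})^{h\T}$ is an extension of torsion-free groups. The case $d=0$ completes the proof of (i).

\subsection{Complete intersections}\label{SS:lci}
Now let $X$ be a Mazur--Ogus variety, and let $A'\to A$ be as in (ii). Generators of $\m_{A'}$ give a map from $\Lambda=\Sph[z_1,\dots,z_r]$ to $A'$, and $\ob$ factors through $\TC_0^-(X_A/\Lambda)$. By Lemma \ref{L:free} this is a sum of groups $\TC^-_j(A/\Lambda)$, so it suffices to show that these are torsion-free.

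The kernel of $k[z_1,\dots,z_r]\to A$ is locally generated by a regular sequence. Hence $\THH(A/\Lambda)/u=\HH(A/k[z_1,\dots,z_r])$ has even homotopy groups, and by induction on the degree so does $\THH(A/\Lambda)$. Therefore $\TC^-_*(A/\Lambda)$ embeds in $\TP_*(A/\Lambda)$, and both $\TP(A/\Lambda)$ and $\TP(A/\Lambda)/p=\HH(A/k[z_1,\dots,z_r])^{t\T}$ are even. So $p$ is injective on the $W$-module $\TP_*(A/\Lambda)$. This proves (ii).

\subsection{Dimension at most $3$}
The ordinary case of (iii) follows from \ref{SS:ord}, so let $\dim X\leq3$. The Frobenius of the free module $\THH(X)$ is determined up to homotopy by its values on a basis, and $\TP_*(k)$ is even. Hence the summands of even degree in Lemma \ref{L:free} form a direct factor $M$ of the cyclotomic module $\THH(X)$. It is $(-2)$-connective, and $H:=\pi_{-2}M$ equals $\HH_{-2}(X/k)$. It suffices to show that $\ob(x)=0$ for $x\in\TC_0(M_A)$.

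Write $A'$ as a quotient of $P=k[z_1,\dots,z_r]/(z_1^l,\dots,z_r^l)$, and let $J$ be the kernel of $P\to A$. For an ideal $\fa\subset P$ put $G(\fa)=\TC_{-1}(M_P,\fa)$. If $\fa^2\subset\fb\subset\fa\subset\m_P$, then Lemma \ref{L:conn} (ii) gives an exact sequence
\begin{equation}\label{E:G}
G(\fb)\to G(\fa)\xrightarrow{\chi}H\otimes_k\fa/\fb.
\end{equation}
Let $\xi\in G(J)$ be the boundary of $x$. Then $\ob(x)$ is an image of $\xi$, and we show that $\xi=0$.

Choose a chain $\m_P=\fa_0\supset\fa_1\supset\dots\supset0$ of ideals of the form $(z_1^{l_1},\dots,z_r^{l_r})$, raising one exponent by one at each step. Suppose that $\xi$ lifts to $\xi_j\in G(J\cap\fa_j)$. Since $\xi_j$ dies in $\TC_{-1}(M_P)$, its image in $H\otimes\fa_j/\fa_{j+1}$ is a value of $\ob$ for the extension $P/\fa_{j+1}\to P/\fa_j$. It is therefore zero by \ref{SS:lci}. The module $(J\cap\fa_j)/(J\cap\fa_{j+1})$ embeds in $\fa_j/\fa_{j+1}$, so by \eqref{E:G} the class $\xi_j$ lifts to $G(J\cap\fa_{j+1})$. By induction $\xi$ comes from $G(0)=0$. \qed

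\section{Proof of Theorem \ref{T:fail}}\label{S:fail}

Throughout this section $n=p^2$ and $m=3n-1$. The ring in the next lemma is related to Koblitz's example of an ideal without divided powers \cite[\S 3]{BOnotes}. The transfers used afterwards are those of Cartier theory for $K$-groups \cite{Stienstra}.

\begin{lem}\label{L:ring}
For every $s\geq1$ there are an Artinian local $k$-algebra $R$, a nonzero $\epsilon\in\m_R$ with $\m_R\epsilon=0$, and elements $z_1,\dots,z_{2n-1}\in R$, each a product of $s$ elements of square zero, such that
$$
\prod_i(z-z_i)=z^{n-1}(z^n-\epsilon)\quad\text{in }R[z].
$$
\end{lem}
\begin{proof}
Let $P=k[y_{ij}]/(y_{ij}^2)$, where $1\leq i\leq2n-1$ and $1\leq j\leq s$. Put $z_i=y_{i1}\cdots y_{is}$, and let $e_j$ be the elementary symmetric functions of the $z_i$. Let $R$ be the quotient of $P$ by $\m_Pe_n$ and the $e_j$ with $j\neq0,n$, and put $\epsilon=e_n$. Only $\epsilon\neq0$ needs proof.

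Let $\lambda:P\to k$ be the linear form which is $1$ on each product of $n$ distinct $z_i$ and $0$ on all other monomials in the $y_{ij}$. For a monomial $\mu$ we have $\lambda(\mu e_j)=0$ unless $\mu$ is a product of $n-j$ distinct $z_i$, and in that case $\lambda(\mu e_j)=\binom{n-1+j}{j}$. By Lucas' theorem this is $0$ for $0<j<n$ and $1$ for $j=n$. So $\lambda$ factors through $R$, and $\lambda(\epsilon)=1$.
\end{proof}

\begin{prop}\label{P:realize}
Let $X$ be smooth and proper of dimension $\delta$ over $k$. Let $a_1,\dots,a_c\in D_d$, with $c\geq2$, satisfy
$$
a_1\in uD_{d-2},\qquad\can(a_{j+1})=\varphi(a_j)\ \ (1\leq j<c),\qquad\bar a_2\neq0.
$$
Let $r\geq0$ be an integer with
\begin{equation}\label{E:bound}
r+2\lfloor(p^{c+1}-1)/m\rfloor\geq d+\delta.
\end{equation}
Then there are an extension $A'\to A$ of $k$-algebras, small if $r=0$, and a class $x\in K_{d+2}(X_A,\m_A)$ with $\ob(x)\neq0$.
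\end{prop}

The proof occupies \ref{P:step1}--\ref{P:step4}.

\begin{pg}\label{P:step1}
We first construct a class in low weights. Put $M=\THH(X)$, which is $(-\delta)$-connective. For integers $m_1,\dots,m_l\geq2$, let
$$
U(m_1,\dots,m_l)=\bigoplus_{j\geq0}M\otimes\Bcy_{m_1}[p^j]\otimes\dots\otimes\Bcy_{m_l}[p^j].
$$
By \ref{P:bar} this is a cyclotomic spectrum mapping to $\THH(X_B,\m_B)$, where $B=k[z_1,\dots,z_l]/(z_i^{m_i})$. The summands with $j>i$ form a cyclotomic subobject $U_{>i}$, and we write $U_{\leq i}$ for the quotient. The graded pieces of this filtration have null Frobenius, and their connectivity tends to infinity. So Lemma \ref{L:filt} applies to each $U_{>i}$.

Let $\theta_j\in\pi_1(\THH(k)\otimes\Bcy_m[p^j])^{h\T}$ be the weight $p^j$ component of the trace of the unit $(1-w)^{-1}\in K_1(k[w]/w^m)$. This trace comes from $\TC_1$, so $\can(\theta_{j+1})=\varphi(\theta_j)$. The Dennis trace of a unit is its logarithmic derivative, so $\theta_2$ maps to $\pm w^{n-1}dw$ in Hochschild homology.

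Consider $\sum_{j=1}^ca_j\theta_j\in\TC^-_{d+1}(U(m)_{\leq c})$. We have $\can(a_{j+1}\theta_{j+1})=\varphi(a_j\theta_j)$ for $1\leq j<c$. Also $\can(a_1\theta_1)=0$, because $\can(a_1)$ is divisible by $p$ while $\can(\theta_1)$ lies in $\pi_0\THH(k)^{tC_p}=k$. So the sum lifts to a class
$$
\gamma_0\in\TC_{d+1}(U(m)_{\leq c}).
$$
The image of $\gamma_0$ in $\TC_{d+1}(U(m)_{\leq0})$ is zero. Indeed, $U(m)_{\leq0}=M\otimes\T_+$ has vanishing Tate construction, so its $\TC$ equals its $\TC^-$, and our sum has no term with $j=0$.
\end{pg}

\begin{pg}\label{P:step2}
Next we pass to $K$-theory. Let
$$
G=k[x_1,\dots,x_r]/(x_1^{n+1},\dots,x_r^{n+1}),\qquad g=x_1\cdots x_r,
$$
so that $g^n\neq0$. The substitution $w\mapsto gz$ induces a map from $U(m)$ to $U=U(m,n+1,\dots,n+1)$, with $r$ entries $n+1$. By \ref{P:bar} and \eqref{E:bound}, the summands of $U_{>c}$ are $d$-connective. So $\TC_d(U_{>c})=0$, and the image of $\gamma_0$ in $\TC_{d+1}(U_{\leq c})$ lifts to $\TC_{d+1}(U)$. By \eqref{E:torsion}, a lift gives a class
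$$
\gamma\in K_{d+1}(X_{G[z]/z^m}).
$$
The part of its Dennis trace of weight $n$ in $z$ is the image of $\pm\bar a_2\otimes w^{n-1}dw$.

Choose $s\geq\max(1,d+\delta+1)$. We claim that $\gamma$ dies under the map
\begin{equation}\label{E:dies}
k[z]/z^m\to k[y_1,\dots,y_s]/(y_1^2,\dots,y_s^2),\qquad z\mapsto y_1\cdots y_s.
\end{equation}
This map sends $U$ to $U'=U(2,\dots,2,n+1,\dots,n+1)$, with $s$ entries $2$. The summands of $U'_{>0}$ are $(s-\delta)$-connective, so $\TC_{d+1}(U')\to\TC_{d+1}(U'_{\leq0})$ is injective. The image of our class in the latter group is zero by the end of \ref{P:step1}. This proves the claim.
\end{pg}

\begin{pg}\label{P:step3}
Let $B$ be a $k$-algebra and $h\in B[z]$ a monic polynomial dividing $z^m$. Pull $\gamma$ back along $k[z]/z^m\to B[z]/h$, and then apply the transfer for the finite free $B$-algebra $B[z]/h$. This gives a class
$$
\langle h\rangle\in K_{d+1}(X_{G\otimes B}),
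$$
natural in $B$. The exact sequence $0\to B[z]/h_2\to B[z]/h_1h_2\to B[z]/h_1\to0$ and additivity of $K$-theory give $\langle h_1h_2\rangle=\langle h_1\rangle+\langle h_2\rangle$.

Take $R$ as in Lemma \ref{L:ring}. The polynomial $z^{n-1}(z^n-\epsilon)$ divides $z^m$, with quotient $z^n+\epsilon$. The maps $z\mapsto z_i$ and $z\mapsto0$ factor through \eqref{E:dies}, so $\langle z-z_i\rangle=\langle z\rangle=0$. Therefore
\begin{equation}\label{E:zero}
\langle z^n-\epsilon\rangle=0\quad\text{in }K_{d+1}(X_{G\otimes R}).
\end{equation}

Let $\eta$ be the class $\langle z^n-\epsilon\rangle$ formed over the ring of dual numbers $k[\epsilon]\subset R$. Modulo $\epsilon$ it is $n\langle z\rangle=0$, so it lies in the direct summand $K_{d+1}(X_{G[\epsilon]},(\epsilon))$. Put
$$
A'=G\otimes R,\qquad I=G\epsilon,\qquad A=A'/I.
$$
This extension is small if $r=0$. By \eqref{E:zero}, the image of $\eta$ in $K_{d+1}(X_{A'},I)$ is $\partial x$ for some $x\in K_{d+2}(X_A)$. After subtracting a constant class, $x$ lies in $K_{d+2}(X_A,\m_A)$. By naturality, $\ob(x)=\chi(\eta)$ in $\HH_d(X/k)\otimes G\epsilon$.
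\end{pg}

\begin{pg}\label{P:step4}
It remains to compute $\chi(\eta)$. By \eqref{E:rho} it is, up to sign, $\epsilon$ times the coefficient of $d\epsilon$ in the Dennis trace of $\eta$, after projecting $\HH(G/k)$ to $G$. The Dennis trace commutes with transfers, and under the K\"unneth formula our transfer acts only on the factor $\HH(k[z]/z^m)$.

The transfer on $\HH_1$ can be computed for the polynomial rings $k[v]\subset k[z]$, with $v=z^n$, followed by $v\mapsto\epsilon$. There it is homogeneous and $k[v]$-linear. After inverting $v$ it sends $dz/z$ to $dv/v$, because the norm of $z$ is $\pm v$. So it sends $z^{n-1}dz$ to $dv$, and no other weight contributes to the coefficient of $d\epsilon$. After projecting to $G$, the image of $w^{n-1}dw$ is $g^nz^{n-1}dz$. By \ref{P:step2} we conclude that
$$
\ob(x)=\pm\bar a_2\otimes g^n\epsilon\neq0.
$$
This proves Proposition \ref{P:realize}. \qed
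\end{pg}

\begin{pg}\label{P:product}
We now prove Theorem \ref{T:fail} (i). Put $Y=X\times Z^{\delta+2}$. If $X$ is ordinary, then $\THH(Y)$ is a sum of shifts of $\THH(k)$ by Lemma \ref{L:ord} and the K\"unneth formula, and \ref{SS:ord} applies.

If $X$ is not ordinary, apply Lemma \ref{L:nonord} and then Proposition \ref{P:realize}, with $c=2$ and $r$ large. We get $x\in\TC_{d+2}(X_A,\m_A)$ with $\ob(x)\neq0$, where $|d|\leq\delta$. By Lemma \ref{L:ord} there are classes in $\TC_1(Z)$ and $\TC_{-1}(Z)$ with nonzero images in Hochschild homology. Taking products gives such a class $y\in\TC_{-d-2}(Z^{\delta+2})$. Then
$$
xy\in\TC_0(Y_A,\m_A)=K_0(Y_A,\m_A),\qquad\ob(xy)=\pm\ob(x)\otimes\bar y\neq0.
$$
Every element of $K_0(Y_A)$ is the class of a perfect complex, so \eqref{E:ob} gives (i).
\end{pg}

\begin{pg}
For (ii), let $X$ be a curve and let $H=H^1_{\mathrm{crys}}(X/W)$, with its operators $F$ and $V$. By \ref{P:BMS} we have $\TP_1(X)=H$, $D_1=VH$ and $uD_{-1}=pH$, and $\varphi=F/p=V^{-1}$ on $D_1$. Moreover $VH/pH=H^0(\Omega^1)$, and $V$ acts on this space as the Cartier operator \cite{Oda}. With $d=\delta=1$, condition \eqref{E:bound} holds for $r=0$ as soon as $p^{c+1}\geq3p^2$.

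If $p$ is odd, take $c=2$ and let $X$ be a supersingular elliptic curve. Let $a_2\in VH$ lift a nonzero differential, and put $a_1=Va_2\in pH$.

If $p=2$, take $c=3$ and let $X$ be the curve $y^2+y=x^5$ of genus $2$. The Cartier operator sends $x\,dx$ to $dx$ and $dx$ to $0$. Let $a_3\in VH$ lift $x\,dx$, and put $a_2=Va_3$ and $a_1=Va_2\in pH$.

In both cases Proposition \ref{P:realize} and the argument of \ref{P:product} give a small extension for which $\ob$ is nonzero on $K_0((X\times Z^3)_A)$. This group is generated by vector bundles, so one of them has $\sigma_E(\omega(E))\neq0$. \qed
\end{pg}

\section{Lifting semiregular complexes}\label{S:lift}

\begin{pg}\label{P:small}
For a small extension and a perfect complex $E$ on $X_A$, we have $\Ext^2(E,E\otimes I)=\Ext^2(E_k,E_k)\otimes I$ and $\sigma_E=\sigma_{E_k}\otimes I$. So if $E_k$ is semiregular, then $E$ lifts if and only if $\ob([E])=0$. We also use that a compatible system of perfect complexes on the thickenings of $X_k$, in a smooth proper scheme over a complete local ring, is algebraizable \cite[3.6.1]{Lieblich}.
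\end{pg}

\begin{proof}[Proof of Theorem \ref{T:lift}]
By \ref{P:small}, (ii) implies (iii), and (iii) clearly implies (i). Assume (i). Let $A'\to A$ be a small extension of $R$-algebras to which Theorem \ref{T:rigid} (i) applies. Choose $y\in K_0(X_{A'})$ lifting $[E]$. For any deformation $E_A$ of $E$ we have $\ob([E_A])=\ob(y|_{X_A})=0$, so $E_A$ lifts to $A'$. This proves (ii) when $X_k$ is ordinary.

When $R$ is reduced we use the classical test by curves. By Milnor patching and the finiteness of $\Ext^1(E,E)$, the deformation functor satisfies Schlessinger's conditions. It thus has a hull $P/J$, with $P=R[[t_1,\dots,t_r]]$ and $J\subset\m_P^2+\m_RP$. Suppose that $0\neq f\in J$. Since $P$ is reduced, it has a prime $\mathfrak p$ with $f\notin\mathfrak p$ and $\dim P/\mathfrak p=1$. The normalization $V$ of $P/\mathfrak p$ is a discrete valuation ring with residue field $k$, and $JV=(\pi^m)$ for a uniformizer $\pi$ and some $m\geq1$.

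Let $\psi:P\to V/\pi^{m+1}$ be the natural map. Modulo $\pi^m$ it kills $J$, and so defines a deformation over $V/\pi^m$. This deformation lifts to $V/\pi^{m+1}$ by the first paragraph. By versality there is an $R$-algebra map $\psi':P\to V/\pi^{m+1}$ which kills $J$ and agrees with $\psi$ modulo $\pi^m$. The difference $\psi-\psi'$ is an $R$-derivation into $\pi^m/\pi^{m+1}$, so it kills $\m_P^2+\m_RP$. Hence $\psi(J)=0$, a contradiction. Thus $J=0$.
\end{proof}

\begin{pg}\label{P:lambda}
We turn to Theorem \ref{T:padic}. Put $V_n=V/\pi^n$ and resolve it by the exterior algebra $V[\xi]$ with $d\xi=\pi^n$. The normalized Hochschild complex over $V$ has basis $a_j=1\otimes\xi^{\otimes j}$ in degree $2j$ and $b_j=\xi\otimes\xi^{\otimes j}$ in degree $2j+1$. Up to sign, the differential sends $b_j$ to $\pi^na_j$, Connes' operator sends $b_j$ to $(j+1)a_{j+1}$, and both kill $a_j$. After adjusting the signs of the basis, $\mathrm{HC}^-_2(V_n/V)$ is the quotient of $\prod_{j\geq1}Va_j$ by all infinite linear combinations of the elements $\pi^na_j-(j+1)a_{j+1}$ with $j\geq1$.

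The valuation of $\pi^{nj}/j!$ is at least $n+(j-1)(n-e/(p-1))$. For $n\geq m$ we may therefore define
$$
\lambda_n:\mathrm{HC}^-_2(V_n/V)\to\pi^nV,\qquad\sum c_ja_j\mapsto\sum c_j\frac{\pi^{nj}}{j!},
$$
and the value is congruent to $c_1\pi^n$ modulo $\pi^{n+1}$. Hence a class killed by $\lambda_n$ has image divisible by $\pi$ in $\HH_2(V_n/V)=V_na_1$. It is therefore killed by the map $\kappa$ to $\pi^n/\pi^{n+1}$. The projection $V_{n+1}\to V_n$ is modeled by $\xi\mapsto\pi\xi$, which sends $a_j$ to $\pi^ja_j$. So the $\lambda_n$ are compatible.
\end{pg}

\begin{proof}[Proof of Theorem \ref{T:padic}]
The spectral sequences from Hodge cohomology to $\HH_*(X/V)$, and from there to $\mathrm{HC}^-_*(X/V)$, degenerate on the generic fiber. By torsion-freeness they degenerate over $V$. So $\HH(X/V)$ is a finite sum of shifts of $V$ with trivial $\T$-action. Fix such a splitting and put $H=\HH_{-2}(X/V)$.

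By the K\"unneth formula, $H\otimes\mathrm{HC}^-_2(V_n/V)$ is a direct factor of $\mathrm{HC}^-_0(X_n/V)$. The map $\ob$ for $V_{n+1}\to V_n$ is the Chern character, followed by the projection to this factor and $1\otimes\kappa$. Using $\lambda_n$ in place of $\kappa$ gives compatible homomorphisms
$$
\ell_n:K_0(X_n)\to\pi^nH\subset H\qquad(n\geq m),
$$
and by \ref{P:lambda}, $\ell_n(x)=0$ implies $\ob(x)=0$. Since $H$ is torsion-free, \eqref{E:torsion} shows that $\ell_m(x)$ depends only on $x|_{X_1}$.

By \cite[Theorem D]{AMMN}, the condition on the crystalline Chern character holds if and only if $[E_1]$ lifts to $\pi_0(\varprojlim K(X_n))\otimes\mathbf Q$. In particular it is necessary. If it holds, there is an integer $N\geq1$ such that $N[E_1]$ lifts to a class $y_n\in K_0(X_n)$ for every $n$. Then $N\ell_m([E])=\ell_n(y_n)\in\pi^nH$ for all $n\geq m$, so $\ell_m([E])=0$. Every lift of $E$ to $X_n$ is therefore killed by $\ell_n$, and so lifts to $X_{n+1}$ by \ref{P:small}. Algebraizing a compatible system of lifts finishes the proof.
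\end{proof}

\begin{rem}\label{R:sharp}
Theorem \ref{T:padic} fails for $m=e/(p-1)$. Suppose that $V$ has residue field $k$ and contains a primitive $p$th root of unity $\zeta$. Let $Z_1$ and $Z_\zeta$ be the lifts of an ordinary elliptic curve with Serre--Tate parameters $1$ and $\zeta$ \cite{Katz}. The identity of the special fiber lifts to a map $Z_1\to Z_\zeta$ modulo $(\zeta-1)=(\pi^m)$ and no further, while multiplication by $p$ lifts over $V$. So the line bundle of the graph on $(Z_1\times Z_\zeta)_{V/\pi^m}$ does not lift, although its $p$th power does. It is semiregular, and its Chern character lies in the Hodge filtration.
\end{rem}

\end{document}
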